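# Two Correlation Lengths in Two Dimensional Coulomb Clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that large clusters of classical charges with $1/r$ repulsion are hexatic-like at low temperature, both in parabolic and in irregular quartic traps. In every ground state of $N$ particles, sixfold bond orientational order persists over at least $\sqrt N/\log N$ lattice spacings. Positional order is lost beyond $N^{1/4}$ spacings, and this length is sharp up to a factor $\sqrt{\log N}$. The two lengths remain separated when $T\log(1/T)\ll N^{-1/3}$. We also bound the number of defects and the decay of the temporal bond orientational correlation. The proof starts from the recently constructed sharp Gaussian minorants for the triangular lattice.

## I. INTRODUCTION

A hexatic keeps the directions of its bonds over distances much longer than those over which it keeps the positions of its particles [1]. Ash, Chakrabarti and Ghosal [2] found signs of such a state in simulations of up to 500 trapped charges. At low temperature the Bragg peaks were diffuse, while the local sixfold order parameter was close to one. Those clusters were too small for the spatial decay of orientational correlations to be measured. Later simulations compared different kinds of disorder [3], and found a polycrystal for $10^5$ charges in a disk [4]. Continuum elasticity explains why defects should be present at $T=0$: the density in a trap is not uniform, and its gradient calls for dislocations [5,6].

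Rigorous work has concentrated on the energy and on uniform systems. Petrache and Serfaty [7] expanded the trapped ground state energy with an error $o(N)$ in our units. A 2026 preprint of OpenAI [8] proves universal optimality of the triangular lattice, and Faulhuber and Petersen [9] deduce uniqueness among periodic configurations. The minorants of Ref. [8] have also been applied to vortex lattices [10]. Closest to our work, Muratov and Simon [11] announce that on a torus with uniform background the excess energy bounds the number of defective Voronoi cells. They also obtain a Korn inequality when there are no defects. These results give neither correlation length in a trap, where the lattice spacing varies and defects must be allowed.

Do the two lengths really separate as the cluster grows? We show that they do, for the Hamiltonians of Ref. [2] and without assuming a reference lattice. A configuration with excess energy $\varepsilon$ per particle has orientational order up to distances of order $1/\varepsilon$, and no positional order beyond $\sqrt{N\varepsilon}$. For ground states one can take $\varepsilon=N^{-1/2}\log N$.

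Section II states the model and the results. Section III treats static order, Sec. IV treats dynamics, and Sec. V concludes. The energy estimates are proved in the supplementary materials.

## II. MODEL AND METHOD

### A. Hamiltonian and density profile

With $L=\sqrt N$, let
$$H=\sum_{i<j}\frac1{|x_i-x_j|}+\sum_i L\,V(x_i/L).\tag{1}$$
The trap is either $V=r^2$ or
$$V=x^4/b+by^4-2\lambda x^2y^2+\gamma(x-y)xyr,$$
with $b=\pi/4$, $\lambda\in[0.565,0.635]$ and $\gamma\in[0.1,0.2]$, as in Ref. [2]. Both are homogeneous, so a dilation reduces any trap strength to Eq. (1). In these units the particle spacing is of order one, and $T$ is proportional to the inverse Coulomb coupling $1/\Gamma$.

Throughout, $N$ is large. We write $A\lesssim B$ for $A\le CB$. The positive constants $C,c$ depend on $V$ and on the fixed choices below, but not on $N$, $T$ or the configuration.

Let $I(\mu,\mu')=\iint|x-y|^{-1}d\mu\,d\mu'$. Let $\mu$ be the probability density minimizing $\frac12I(\mu,\mu)+\int V\mu$. For some constant $c_V>0$, the function $\zeta=\mu*|y|^{-1}+V-c_V$ is nonnegative and vanishes on the support $\Sigma$ of $\mu$. Let $d$ be the distance to $\partial\Sigma$. Section S1 shows that $\Sigma$ is a Lipschitz domain, that $\nabla\mu\ne0$ almost everywhere in it, and that
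$$d\lesssim\mu\lesssim d^{1/2},\qquad|\nabla^k\mu|\lesssim\mu\,d^{-k}\quad(k=1,2).\tag{2}$$
The local density is $n(x)=\mu(x/L)$, and the local lattice spacing is $a(x)=(2/\sqrt3\,n(x))^{1/2}$, so that $\frac{\sqrt3}{2}a^2n=1$. We set $\nu=\sum_i\delta_{x_i}$.

### B. Order parameters and main result

Let $\psi_6(i)$ be the mean of $e^{6i\theta_{ij}}$ over the Voronoi neighbors $j$ of particle $i$, where $\theta_{ij}$ is the bond angle. Let $\phi_6(i)\le|\psi_6(i)|$ be the modulus of $\psi_6(i)^*$ times the mean of $\psi_6$ over those neighbors.

Fix a compact set $K$ in the interior of $\Sigma$, itself with nonempty interior. A bar denotes the average over $z\in LK$. If $\Psi(z)$ is the value of $\psi_6$ at the particle nearest to $z$, the orientational correlation is
$$g_6(\mathbf r)=\overline{\operatorname{Re}\Psi(z+\mathbf r)\Psi(z)^*}.$$

Positional order is measured by $\rho(k)=\sum_ie^{ik\cdot x_i}$ and by its restriction to a window of radius $R$:
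$$\rho_R(z,k)=\sum_i\omega\Big(\frac{x_i-z}R\Big)e^{ik\cdot x_i},\qquad \mathcal B(R)=\overline{\max_{k_1\le|k|\le k_2}\frac{|\rho_R(z,k)|}{\rho_R(z,0)}}.$$
Here $0\le\omega\le1$ is smooth, radial, supported in the unit disk and equal to one for $|x|\le1/2$. Empty windows count as zero. The fixed interval $[k_1,k_2]\subset(0,\infty)$ contains the first Bragg wave number $4\pi/(\sqrt3a)$ throughout $LK$. Each window may choose its own best wave vector, so $\mathcal B(R)=1$ for a perfect crystal of any orientation.

Finally, with $E_0=\min H$, define
$$\varepsilon=\frac{H-E_0}N+\frac{\log N}{\sqrt N}.$$

**Theorem 1.** *Every configuration has the following properties.*

*(a) All but $O(N\varepsilon)$ particles in $LK$ have six neighbors, and $\sum_{x_i\in LK}(1-\phi_6(i))\lesssim N\varepsilon$.*

*(b) $1-g_6(\mathbf r)\lesssim\varepsilon(1+|\mathbf r|)$ for all $\mathbf r$.*

*(c) For $C\le R\le cL$ we have $1-\mathcal B(R)\lesssim\varepsilon R^2$. If $\nabla\mu\ne0$ on $K$, then also*
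$$\mathcal B(R)\lesssim\big(\sqrt{N\varepsilon}/R\big)^{1/2}.$$

*(d) If $\varepsilon\to0$ as $N\to\infty$, then $\max_{k_1\le|k|\le k_2}|\rho(k)|/N\to0$.*

**Theorem 2.** *In the Gibbs state at $0<T\le1/2$,*
$$\varepsilon_T:=\langle\varepsilon\rangle\lesssim N^{-1/2}\log N+T\log(1/T).$$

The bounds in (a)–(c) are concave in $\varepsilon$, so they hold for thermal averages with $\varepsilon_T$ in place of $\varepsilon$. For ground states, and also for $T\lesssim N^{-1/2}$, they give three regimes wherever $\nabla\mu\neq0$:

| Distance $R$ | Positional order | Orientational order |
|---|---|---|
| $C\le R\ll N^{1/4}/\sqrt{\log N}$ | $\mathcal B\to1$ | $g_6\to1$ |
| $N^{1/4}\sqrt{\log N}\ll R\ll\sqrt N/\log N$ | $\mathcal B\to0$ | $g_6\to1$ |
| $\sqrt N/\log N\lesssim R\le c\sqrt N$ | $\mathcal B\to0$ | not determined |

The middle row is the hexatic-like regime. At higher temperature it becomes $\sqrt{N\varepsilon_T}\ll R\ll1/\varepsilon_T$, which is nonempty if $T\log(1/T)\ll N^{-1/3}$.

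### C. Energy balance

Write $G_\alpha(x)=e^{-\pi\alpha|x|^2}$ and $r_{ij}=|x_i-x_j|$. Let $c_W\sqrt n$ be the energy per particle of the triangular Wigner crystal of density $n$, and put
$$E_*=\tfrac12I(n,n)+\int LV(x/L)\,n\,dx+c_W\int n^{3/2}dx.$$

**Proposition 3.** *We have $E_0=E_*+O(L\log L)$. Moreover, there are $\delta>0$ and a Schwartz function $\eta$ with $\int\eta=1$ such that the following holds. For every configuration there is $0<\lambda\lesssim1/L$ for which $q=(\eta G_\lambda)*(\nu-n)$ satisfies*
$$\sum_{x_i\in LK}\ \sum_{\substack{j\ne i\\ r_{ij}\le(1+\delta)a(x_i)}}\Big(\frac{r_{ij}}{a(x_i)}-1\Big)^2+\int_{LK}q^2\lesssim N\varepsilon.\tag{3}$$

Sections S2–S4 prove this, and Sec. S5 proves Theorem 2. The proofs rely on computer-assisted results of Refs. [8,9], stated in Sec. S2. Since $K$ is arbitrary, we freely apply Eq. (3) and its consequences on slightly larger compact sets $K'$.

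## III. STATIC PROPERTIES

### A. Local order

Fix $\kappa\ll\delta$. Call a point $x$ *regular* if some triangular lattice of spacing $a=a(x)$ matches the configuration near $x$. This means that each particle within $10a$ of $x$ is within $\kappa a$ of a site, and each site within $10a$ has exactly one particle within $\kappa a$. Tile the plane by closed unit squares. A square is *good* if all its points are regular, and *bad* otherwise.

**Lemma 4.** *Only $O(N\varepsilon)$ bad squares meet $LK$, and they contain $O(N\varepsilon)$ particles.*

*Proof.* For a square with center $x_0$, let $\mathcal S(x_0)$ be the left side of Eq. (3) on $LK'$, with the weight $(1+|x-x_0|)^{-3}$ inserted. The sum of $\mathcal S(x_0)$ over all squares is $O(N\varepsilon)$. We claim that $\mathcal S(x_0)\ge c$ for bad squares. This suffices, because a square with $M$ particles contains at least $cM^2-C$ pairs closer than $a/2$, and Eq. (3) counts those pairs.

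If the claim fails, there are bad squares with $\mathcal S(x_0)\to0$ and $L\to\infty$. Translate $x_0$ to the origin. The count of close pairs bounds occupation numbers polynomially in $|x|$, so we can pass to a limit, both in the configuration and in $q$. The limit has constant $n$ and $a$, and three properties:

- all distances are at least $a$;
- no distance lies in $(a,(1+\delta)a)$;
- $\eta*\nu\equiv n$.

In particular its Voronoi cells $\mathcal V_i$ have bounded diameter.

By Fejes Tóth's inequality [12], $|\mathcal V_i|\ge1/n$, with equality only for the regular hexagon formed by six neighbors at distance $a$. Compactness and the gap in distances show that every other cell has area at least $1/n+c$.

Let $\varphi$ be the convolution of $(1+|x|^2)^{-2}$ with a nonzero, nonnegative, band-limited Schwartz function. Then $|\nabla^k\varphi|\lesssim\varphi$. Put $\varphi_R=\varphi(\cdot/R)$. For large $R$ its spectrum lies where $\hat\eta\ne0$. Hence $\eta*\nu\equiv n$ gives $\sum_i\varphi_R(x_i)=n\int\varphi_R$ and $\sum_i\Delta\varphi_R(x_i)=0$. For any constant $c_1$, therefore,
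$$\sum_i\Big[\int_{\mathcal V_i}\varphi_R-\frac{\varphi_R(x_i)}n-c_1\Delta\varphi_R(x_i)\Big]=0.$$
Choose $c_1$ to cancel the second moment of the regular hexagon. Each hexagonal cell then contributes $O(R^{-3}\varphi_R(x_i))$, and together they contribute $O(1/R)$. Every other cell contributes at least $(c-C/R)\varphi_R(x_i)$. Letting $R\to\infty$ shows that there are no other cells. The limit is thus a triangular lattice, so the squares were eventually good, a contradiction. ∎

Call a Delaunay triangle $\tau$ *regular* if it meets a good square in the region considered. Let $\sigma_\tau$ be $1/L$ plus the largest value of $|r_{ij}/a(x_i)-1|$ over nearest-neighbor bonds within $4a$ of $\tau$. By Eq. (3),
$$\sum_\tau\sigma_\tau^2\lesssim N\varepsilon.\tag{4}$$
Near $\tau$, the angles between adjacent bonds are $\pi/3+O(\sigma_\tau)$. So $1-\phi_6\lesssim\sigma_\tau^2$ at its vertices, which proves Theorem 1(a).

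### B. Positional order

Let $C\le r\le\varepsilon^{-1/2}$. Call $z$ *$r$-good* if the disk $B(z,4r)$ meets only good squares. By Lemma 4, this fails for a fraction $O(\varepsilon r^2)$ of the centers.

In such a disk, which is simply connected, six triangles meet at each vertex. There is therefore a continuous, piecewise affine, orientation preserving map $u$ that sends each triangle onto a triangle of the lattice with spacing $a(z)$. It satisfies $\operatorname{dist}(\nabla u,SO(2))\lesssim\sigma_\tau+r/L$.

The rigidity theorem of Friesecke, James and Müller [13] states that on a disk the $L^2$ distance of $\nabla u$ from a single rotation is at most a universal constant times its $L^2$ distance from $SO(2)$. Hence, for some rotation $O$,
$$\int_{B(z,3r)}|\nabla u-O|^2\lesssim e_z:=\sum_{\tau\cap B(z,4r)\ne\emptyset}\sigma_\tau^2+\frac{r^4}{L^2},\qquad\overline{e_z}\lesssim\varepsilon r^2.\tag{5}$$
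The last estimate uses Eq. (4) and $\varepsilon L\ge1$.

*Short distances.* Poincaré's inequality gives a vector $u_0$ with
$$\sum_{x_i\in B(z,r)}|u(x_i)-Ox_i-u_0|^2\lesssim r^2e_z.$$
Take $k=O^Tk_*$, with $k_*$ a shortest reciprocal vector. Since $k_*\cdot u(x_i)\in2\pi\mathbb Z$, we get $|\rho_r(z,k)|\ge(1-Ce_z)\rho_r(z,0)$. Averaging proves the first bound of (c), which is trivial for $R>\varepsilon^{-1/2}$.

*Long distances.* For a primitive lattice vector $\mathbf b$, let $i'$ be the neighbor of $i$ with $u(x_{i'})=u(x_i)+\mathbf b$. The map $i\mapsto i'$ is inverted by the shift $-\mathbf b$, and $x_{i'}-x_i=O^T\mathbf b+O(|\nabla u-O|)$. Relabeling the sum that defines $\rho_r$ and using Cauchy–Schwarz gives
$$\big|1-e^{ik\cdot O^T\mathbf b}\big|\,|\rho_r(z,k)|\lesssim r(1+\sqrt{e_z}).$$
Let $\Delta(z,k)$ be the distance from $|k|$ to the set of lengths of reciprocal vectors at density $n(z)$. For one of two basis vectors $\mathbf b$, the first factor is at least $c\Delta$. Therefore
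$$r^{-2}|\rho_r(z,k)|\lesssim\min\{1,(r\Delta)^{-1}\}+Y(z)\le(r\Delta)^{-2/3}+Y(z),\tag{6}$$
where $Y$ does not depend on $k$ and $\overline Y\lesssim\varepsilon r^2$. Here $Y=e_z$ at $r$-good centers, and $Y=r^{-2}\nu(B(z,r))$ at the others. Lemma 4 bounds the average of the latter.

The reciprocal lengths are proportional to $\sqrt{n}$, whose gradient is of order $1/L$ when $\nabla\mu\ne0$. In a disk of radius $R\le cL$, the set $\{\Delta\le s\}$ thus has area $O(RLs)$, uniformly in $k$. It follows that $\Delta^{-2/3}$ has mean $O((L/R)^{2/3})$ in that disk.

A window of radius $R\geq r$ is a superposition of windows of radius $r$, up to an error $O(r/R)$ in the weight. So Eq. (6) gives
$$R^{-2}\,\overline{\max_k|\rho_R(z,k)|}\lesssim\Big(\frac L{rR}\Big)^{2/3}+\varepsilon r^2+\frac rR.\tag{7}$$
Put $w=L\sqrt\varepsilon/R$. We may assume that $w$ is small, and then $\varepsilon\lesssim w^2$ is small too. The choice $r=w^{1/4}\varepsilon^{-1/2}$ is admissible and makes the right side $O(w^{1/2})$. By Lemma 4, $\rho_R(z,0)\gtrsim R^2$ except for a fraction $O(\varepsilon)$ of the centers. This completes (c).

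For (d), take $R=\varepsilon^{1/4}L$ and note that $\rho(k)$ is the integral of $\rho_R(z,k)$ over $z$, divided by $R^2\int\omega$. By Eq. (7), centers in $LK$ contribute $o(N)$. Regular triangles have area $(1+O(\sigma_\tau))/2n$, so those centers carry total particle weight at least $N\int_K\mu-o(N)$. The other centers thus contribute at most $N(1-\int_K\mu)+o(N)$. Now let $K$ exhaust the interior points of $\Sigma$ at which $\nabla\mu\ne0$.

### C. Bond orientational order

Adding up rotations bond by bond would give order only up to distances $\varepsilon^{-1/2}$. To reach $1/\varepsilon$, we show that the gradient of the order parameter is a divergence, up to terms quadratic in the strain. This plays the role of the rigidity estimates for fields with dislocations [14,15], but it works directly with the sixfold parameter and needs no global choice of lattice axes.

Use complex coordinates. Map each regular triangle affinely, preserving orientation, onto a triangle of a fixed lattice of unit spacing. Write the differential as $A\,dz+B\,d\bar z$, with $A=|A|e^{-i\theta}$. Define
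$$\psi=e^{6i\theta},\qquad\beta=B/A,\qquad\xi=\log(|A|a),$$
with $a$ evaluated at the centroid. These quantities do not depend on the choice of target triangle, and
$$|\beta|+|\xi|+|\psi-\Psi|\lesssim\sigma_\tau.$$
Take $K'$ to be a finite union of squares, and set $\psi=\beta=\xi=0$ off the regular triangles belonging to $LK'$.

Consider an edge between two regular triangles, with complex unit normal $\mathsf n$, and denote jumps by brackets. Choose adjacent target triangles. The tangential derivative is continuous, so $A(1-\beta\bar{\mathsf n}^2)$ has no jump. Taking logarithms,
$$[\xi]-i[\theta]=\bar{\mathsf n}^2[\beta]+O(\sigma_\tau^2+1/L).$$
Also $[\psi]=6i\psi[\theta]+O(\sigma_\tau^2)$. This relation and its complex conjugate therefore give, with the same error,
$$\mathsf n[\psi]\simeq6\mathsf n[\psi\xi]-6\bar{\mathsf n}[\psi\beta],\qquad\bar{\mathsf n}[\psi]\simeq6\mathsf n[\psi\bar\beta]-6\bar{\mathsf n}[\psi\xi].$$
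For a piecewise constant function $f$, the distributions $\bar\partial f$ and $\partial f$ are the line densities $\frac12\mathsf n[f]$ and $\frac12\bar{\mathsf n}[f]$. The boundary of the union of regular triangles has length $O(N\varepsilon)$, by Lemma 4 and $L\le N\varepsilon$. Hence
$$\nabla\psi=\operatorname{div}M+m,\qquad\|M\|_2^2+\|m\|_1\lesssim N\varepsilon.\tag{8}$$
Here the entries of $M$ are linear combinations of $\psi\xi$, $\psi\beta$ and $\psi\bar\beta$, and $m$ is a measure.

Let $D_{\mathbf r}f=f(\cdot+\mathbf r)-f$ and $r=|\mathbf r|$. With $p_t$ the heat kernel, put
$$\mathcal K=-D_{\mathbf r}\int_0^{r^2}\nabla p_t\,dt+\mathbf r\int_0^1p_{r^2}(\cdot+s\mathbf r)\,ds.$$
Then $\operatorname{div}\mathcal K=D_{\mathbf r}\delta_0$, $\|\mathcal K\|_1\lesssim r$ and $|k||\hat{\mathcal K}(k)|\lesssim1$. Consequently
$$D_{\mathbf r}\psi=\mathcal K*m+\mathcal K*\operatorname{div}M.$$
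Pair this identity with $D_{\mathbf r}\psi$, whose modulus is at most two:
$$\|D_{\mathbf r}\psi\|_2^2\lesssim r\|m\|_1+\|D_{\mathbf r}\psi\|_2\|M\|_2.$$
By Eq. (8), $\|D_{\mathbf r}\psi\|_2^2\lesssim N\varepsilon(1+r)$.

Equation (4) and Lemma 4 bound the integrals of $|\Psi-\psi|^2$ and $1-|\Psi|^2$ over $LK'$ by $O(N\varepsilon)$. Since
$$2(1-\operatorname{Re}\Psi'\Psi^*)=|\Psi'-\Psi|^2+(1-|\Psi'|^2)+(1-|\Psi|^2),\tag{9}$$
part (b) follows for $r\le cL$. For larger $r$ it is trivial. Theorem 1 is proved.

## IV. DYNAMIC PROPERTIES

Let the particles have unit mass and follow Newton's equations, starting from equilibrium at temperature $T\le1/2$. Define
$$g_6(t)=\frac{\big\langle\sum_{x_i(0)\in LK}\operatorname{Re}\psi_6(i,t)\,\psi_6(i,0)^*\big\rangle}{\langle\nu(LK)\rangle}.$$

**Theorem 5.** $\;1-g_6(t)\lesssim\varepsilon_T+(\varepsilon_T\sqrt T\,|t|)^{2/3}$.

Orientation therefore cannot relax before a time of order $1/(\varepsilon_T\sqrt T)$. This exceeds the time needed to travel one spacing at thermal speed by the factor $1/\varepsilon_T$.

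*Proof.* We may assume that $\varepsilon_T$ is small, so $\langle\nu(LK)\rangle\gtrsim N$. We replace $\psi_6$ by a slowly varying function of the positions.

Extend $a$ outside $LK'$ as a Lipschitz function bounded above and below. Let $c_j\in[0,1]$ be a Lipschitz function of $\min_{l\neq j}r_{jl}/a(x_j)$ that vanishes below $1/2$ and equals one above $3/4$. Let $\chi\geq0$ be a Lipschitz function supported in $[1/2,3/2]$ and equal to one on $[3/4,5/4]$. For $C\le r\le cL$ put
$$Y_i=\frac1{r^2}\sum_{j\ne l}\omega\Big(\frac{x_j-x_i}r\Big)c_jc_l\,\chi\Big(\frac{r_{jl}}{a(x_j)}\Big)e^{6i\theta_{jl}},\qquad\Theta_i=\frac{Y_i}{\max(|Y_i|,c_0)},$$
with $c_0>0$ small.

Only uniformly separated particles enter the sum, and a particle is the nearest neighbor of at most six others. So the gradient of $\Theta_i$ in $x_i$ is $O(1/r)$, while $O(r^2)$ other particles have gradients $O(r^{-2})$. The full gradient obeys $|\nabla\Theta_i|^2\lesssim r^{-2}$. Stationarity and the Maxwell distribution give
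$$\langle|\Theta_i(t)-\Theta_i(0)|^2\rangle\le t^2\langle|\dot\Theta_i|^2\rangle\lesssim Tt^2/r^2.$$

A particle $j$ in a good square contributes $6r^{-2}\omega\,\psi_6(j)$ to $Y_i$. These weights add up to more than $2c_0$ unless bad squares fill half of $B(x_i,r/2)$. Lemma 4, Theorem 1(a,b) and Cauchy–Schwarz then give, on any fixed interior set $K''$,
$$\sum_{x_i\in LK''}|\Theta_i-\psi_6(i)|^2\lesssim N\varepsilon r.$$
We apply this at times $0$ and $t$, with $K''$ a neighborhood of $K$. A given particle travels a distance $cL$ with probability $O(Tt^2/L^2)$. By Eq. (9),
$$1-g_6(t)\lesssim\varepsilon_Tr+Tt^2/r^2.$$
Choose $r=\max\{C,(Tt^2/\varepsilon_T)^{1/3}\}$. If this exceeds $cL$, the claim is trivial. ∎

## V. CONCLUSION

The hexatic-like order suggested by Ref. [2] is a property of all ground states of large Coulomb clusters. The positional length is $N^{1/4+o(1)}$ and the orientational length is at least $N^{1/2-o(1)}$, in a cluster of diameter of order $N^{1/2}$. The loss of positional order comes from the density gradient. It needs neither thermal fluctuations nor an irregular trap.

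We have not shown that one orientation extends across the entire cluster. At fixed $T$ we obtain orientational order only up to distances of order $1/(T\log(1/T))$, uniformly in $N$. Our constants are not explicit, so the results do not locate the melting crossover or apply numerically to $N\le500$. They also do not establish glassy relaxation.

---

# Supplementary materials

## S1. The density profile

Both traps are $C^{3,1}$, analytic away from the origin, and homogeneous of degree $p=2$ or $4$. Both $V$ and $\Delta V$ are positive away from the origin. For the irregular trap this follows from
$$V\ge\Big(\frac{1-\lambda}{b+1/b}-\frac\gamma{\sqrt2}\Big)r^4,\qquad\Delta V\ge\Big(12b-4\lambda-\frac{11\sqrt2}2\gamma\Big)r^2.$$

The potential $h=\mu*|y|^{-1}$ solves the obstacle problem for $(-\Delta)^{1/2}$ with obstacle $c_V-V$. For $C^{2,1}$ obstacles the solution is $C^{1,1/2}$ [16]. Hence $\mu$ is $C^{1/2}$ on the plane, which gives $\mu\lesssim d^{1/2}$. For now define $\Sigma=\{\zeta=0\}$.

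*Shape of the support.* We use the directional monotonicity argument from the theory of obstacle problems [17]. Extend $h$ to $X=(y,y_3)\in\mathbb R^3$ as a Coulomb potential, and put $w=X\cdot\nabla h-ph+pc_V$. This function is continuous, harmonic off $\Sigma$, and tends to $pc_V>0$ at infinity. On the plane it equals $y\cdot\nabla\zeta-p\zeta$.

For a planar vector $|e|\le1$, consider
$$C_1w-e\cdot\nabla(h+V)-C_2y_3^2$$
in a large ball. It vanishes on $\Sigma$. It is superharmonic off $\Sigma$ if $C_2$ is large, and positive on the bounding sphere if $C_1$ is then chosen large. So it is nonnegative.

On the plane this says $(C_1y-e)\cdot\nabla\zeta\ge0$. Thus $\Sigma$ is star-shaped about every point of a small disk, and so is a Lipschitz domain.

*Interior bounds.* Inside $\Sigma$ we have $(-\Delta)^{1/2}\mu=\Delta V/2\pi$. On the disk $B(y,d(y))$, write $\mu$ as the Poisson integral of its exterior values plus the Green potential of $\Delta V/2\pi$. Both terms are nonnegative.

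At the center, the Green term is positive, and is at least $cd$ by scaling. Hence $\mu\gtrsim d$, and $\Sigma$ is the support of $\mu$. Its $k$th derivatives there are $O(d^{1-k})$ for $k\le2$, by Schauder estimates.

The Poisson kernel of a centered disk of radius $d$ is a constant times $(d^2-|x|^2)^{1/2}(|x'|^2-d^2)^{-1/2}|x-x'|^{-2}$. Its $k$th derivatives at the center are at most $Cd^{-k}$ times its value. This proves Eq. (2).

Away from the origin, $h$ has analytic boundary values on the interior of $\Sigma$, so $\mu=-\partial_3h/2\pi$ is analytic there. It is not constant, so $\nabla\mu\ne0$ almost everywhere. We also record the following consequences of Eq. (2):
$$|\nabla^k\mu|\lesssim\mu^{1-2k},\qquad\int_\Sigma\frac\mu d<\infty,\qquad|\{0<\mu<s\}|\lesssim s.\tag{S1}$$

## S2. Gaussian minorants

Let $\Lambda_m$ be the triangular lattice of density $m$ and spacing $a_m$. Fourier transforms have kernel $e^{-2\pi ik\cdot x}$. We use two cited facts, rescaled to the Gaussian $G_1$.

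**(M1)** (Ref. [8], Theorem 2.1 and Lemma 6.2.) For each $m>0$ there is a real radial Schwartz function $f$ with $s:=G_1-f\ge0$ and $\hat f\ge0$. The function $s$ vanishes on $\Lambda_m\setminus\{0\}$, and $\hat f$ vanishes on $\Lambda_m^*\setminus\{0\}$.

**(M2)** (Ref. [8], proof of Lemma 5.2, as extracted in the strictness lemma of Ref. [9].) For $m\le1$, $s$ is a positive multiple of $e^{-2\pi u/5}F_1(u)$, where $u=|x|^2/a_m^2$ and $F_1$ is entire. Moreover $F_1>0.000888$ on $[0,1/2]$, and $F_1>0.000888\,(u-1)^2$ on $[1/2,1)$.

By (M2), each $m\le1$ admits a $\delta>0$ such that
$$s(x)\ge\delta\,(|x|/a_m-1)^2\qquad\text{for }|x|\le(1+2\delta)a_m.\tag{S2}$$
By countable subadditivity, one $\delta$ works on a set $\mathcal M\subset[1/2,1]$ of positive outer measure.

Set $e(m)=\sum_{\Lambda_m\setminus\{0\}}G_1$, $A=\hat f(0)$, $B=f(0)$ and $S=\int s=1-A$. All contacts in (M1) are at least double. Poisson summation applied to $f$, $x\cdot\nabla f$ and $|x|^2f$ gives
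$$B=mA-e,\qquad A=\frac\pi m\sum_{\Lambda_m}|x|^2G_1=e'(m),\qquad\int|x|^2s\le\frac S\pi.\tag{S3}$$
The last inequality uses $\Delta\hat f\ge0$ at the zeros of $\hat f$. For $m=0$ we take $f=0$.

Define $J(m)=me(m)-m^2$. Then
$$J=-Bm-Sm^2,\qquad J'=-B-2Sm,\qquad c_W=\tfrac12\int_0^\infty J(m)\,m^{-5/2}dm,$$
where the last formula is Ewald's expression for the lattice energy.

The series for $e$ and its Poisson transform show that $A$ and $B$ vanish to infinite order at $m=0$. They also show that $S$, $1-B$ and $J+m\ge0$ are $O(e^{-cm})$, together with their derivatives.

## S3. Lower bound on the energy

We apply the linear programming bound [18] to each Gaussian component of $1/r$, as in Ref. [19], inside sliding windows in the manner of Ref. [20]. Since $1/|x|=\int_0^\infty G_\alpha\,\alpha^{-1/2}d\alpha$,
$$H=E_*-c_W\!\int n^{3/2}+F+\sum_iL\zeta(x_i/L),\qquad F=\frac12\int_0^\infty\frac{F_\alpha\,d\alpha}{\sqrt\alpha},$$
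where $F_\alpha=\iint_{x\ne y}G_\alpha(x-y)\,d(\nu-n)\,d(\nu-n)$.

For any number $M$ of particles, $F_\alpha\ge-M$ and $F_\alpha\ge\sum_{i\ne j}G_\alpha(x_i-x_j)-CM/\alpha$. Using the first bound for $\alpha\le1$ and the second for $\alpha>1$ gives
$$F\ge c\sum_{i\neq j,\ r_{ij}\le5}r_{ij}^{-1}-CM.\tag{S4}$$

### One Gaussian

Let $\alpha\ge\alpha_*:=L^{-2/5}$ and $D=L\alpha^{5/2}\ge1$. Put $\tilde\alpha=\alpha/(1+1/D)$, and measure lengths in units of $\tilde\alpha^{-1/2}$. The interaction becomes $G_1G_{1/D}$ and the background becomes $v=n/\tilde\alpha$. By Eq. (S1),
$$|\nabla^kv|\lesssim v^{1-2k}D^{-k},\qquad|v(x+y)-v(x)|\lesssim\frac{1+|y|}{Dv(x)+\sqrt D}.\tag{S5}$$
The second bound holds because $v^2$ is Lipschitz with constant $C/D$.

The windows $\chi_z(x)=2D^{-1/2}e^{-2\pi|x-z|^2/D}$ satisfy $\int\chi_z(x)\chi_z(y)\,dz=G_{1/D}(x-y)$. Hence $F_\alpha$ is exactly the integral over $z$ of the $G_1$ energies weighted by $\chi_z(x)\chi_z(y)$.

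In the window at $z$, use (M1) with $m=v(z)$. Writing $\chi=\chi_z$ and completing the square, the weighted energy equals
$$\mathcal R(\alpha,z)-B\int\chi^2d\nu-\int\chi\,\big(s*(\chi v)\big)\,d(2\nu-v),\tag{S6}$$
where
$$\mathcal R=\sum_{i\ne j}\chi(x_i)\chi(x_j)s(x_i-x_j)+\int\hat f\,\big|\widehat{\chi(\nu-v)}\big|^2\ \ge0.$$

The evenness of $s$ and Eqs. (S3), (S5) give
$$|s*(\chi v)-Sv\chi|(x)\lesssim D^{-1/2}e^{-cv(z)}\Big(\frac{v(x)}D+\frac1{Dv(x)+\sqrt D}\Big).$$
We insert this in Eq. (S6) before integrating over $z$. Only explicit functions of $z$ then remain, so no regularity of $f$ in $m$ is needed.

The Hölder bound on $v$ gives $\int D^{-1/2}\chi_z(x)e^{-cv(z)}dz\lesssim e^{-cv(x)}$. The functions $S\circ v$ and $B\circ v$ have second derivatives $O(D^{-2}e^{-cv})$, because $S'$ and $B'$ vanish to infinite order at zero. Averaging them with weight $\chi_z(x)^2$ therefore changes them by $O(e^{-cv}/D)$.

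Now use the formulas for $J$ and $J'$, and return to the original units:
$$F_\alpha\ge\int\mathcal R\,dz+\alpha\int J(n/\alpha)\,dx+\int J'(n/\alpha)\,d(\nu-n)-C\int\vartheta_\alpha\,d(\nu+n),\tag{S7}$$
$$\vartheta_\alpha=\frac{e^{-cn/\alpha}}{Ln\alpha^{3/2}+L^{1/2}\alpha^{5/4}}.$$
Replacing $\tilde\alpha$ by $\alpha$ here costs $O(e^{-cv}/D)$ per particle, which is included in $\vartheta_\alpha$. Integrals of $\mathcal R$ may be read as the integrals of its measurable majorant supplied by Eq. (S6) and the pointwise error bound.

### Summing over Gaussians

For $\alpha<\alpha_*$, write $F_\alpha=Q_\alpha-N$, where $Q_\alpha\ge0$ includes the diagonal. Put $P=\frac12\int_0^{\alpha_*}Q_\alpha\alpha^{-1/2}d\alpha$. By Eq. (S1), replacing $-N$ by $\alpha\int J(n/\alpha)$ costs at most
$$C\int_0^{\alpha_*}\frac{d\alpha}{\sqrt\alpha}\int n\,e^{-cn/\alpha}dx\lesssim L^2\alpha_*^{5/2}=L.$$
Integrating Eq. (S7) over $\alpha\ge\alpha_*$ now gives
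$$F\ge c_W\!\int n^{3/2}+P+\mathcal R_{\rm tot}+\int U(n)\,d(\nu-n)-C\int\vartheta(n)\,d(\nu+n)-CL.\tag{S8}$$
Here $\mathcal R_{\rm tot}=\frac12\iint\mathcal R\,\alpha^{-1/2}dz\,d\alpha$, and
$$U(n)=\frac12\int_{\alpha_*}^\infty J'(n/\alpha)\frac{d\alpha}{\sqrt\alpha},\qquad\vartheta(n)=\frac1{L(n+\alpha_*)^2}.$$
We have $|U^{(k)}(n)|\lesssim(n+\alpha_*)^{1/2-k}$ for $k=1,2$, and $|\vartheta'(n)|\lesssim n^{-1/2}$. By Eq. (S1), $\int\vartheta(n)\,n\,dx\lesssim L\log L$.

It remains to absorb the integrals against $\nu$ into $P$. Let $G_*=\alpha_*G_{\alpha_*}$, a normalized Gaussian of width $\alpha_*^{-1/2}=L\alpha_*^2$. In Fourier variables,
$$P\gtrsim\int|k|^{-1}|\hat G_*|^2\,|\widehat{\nu-n}|^2.$$
Let $\varphi$ be $U(n)$ or $\vartheta(n)-\vartheta(0)$, and let $d_L$ be the distance to $\partial(L\Sigma)$. Then $|\varphi|\lesssim\sqrt n$ and $|\nabla\varphi|\lesssim\sqrt n/d_L$. Splitting at $|x-y|=d_L(x)/2$ gives
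$$\iint\frac{|\varphi(x)-\varphi(y)|^2}{|x-y|^3}\lesssim\int\frac n{d_L}\lesssim L.$$
The left side is a constant times $\int|k||\hat\varphi|^2$. Hence
$$\Big|\int G_**\varphi\;d(\nu-n)\Big|\lesssim\sqrt{LP}.\tag{S9}$$

The Hölder bound on $n$ shows that $G_**\vartheta(n)$ is comparable to $\vartheta(n)$. Since $\nu-n$ has total mass zero, Eq. (S9) gives $\int\vartheta(n)\,d\nu\lesssim L\log L+\sqrt{LP}$.

Finally, $|U(n)-G_**U(n)|\lesssim\vartheta(n)$. Where $n\ge\alpha_*$, Taylor expansion on the scale $Ln^2$ bounds the difference by $C\sqrt n(\alpha_*/n)^4$. Elsewhere, Hölder continuity of $U(n)$ with exponent $1/4$ bounds it by $C\sqrt{\alpha_*}$. Both are $O(\vartheta)$, since $\alpha_*^{5/2}=1/L$.

Inserting these bounds in Eq. (S8) and using $C\sqrt{LP}\le P+C'L$, we obtain
$$H\ge E_*+\mathcal R_{\rm tot}+\sum_iL\zeta(x_i/L)-CL\log L.\tag{S10}$$

### Extracting Eq. (3)

The upper bound of Sec. S4 turns Eq. (S10) into $\mathcal R_{\rm tot}\lesssim N\varepsilon$.

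Fix $z\in LK'$. The values of $\alpha$ with $n(z)/\tilde\alpha\in\mathcal M$ lie in a fixed compact interval and have outer measure at least $c$. For them, $\chi_z^2\gtrsim1/L$ within distance $2\sqrt L$ of $z$. Apply Eq. (S2) and integrate over $z$. This gives the first term of Eq. (3), with $a(z)$ in place of $a(x_i)$ and averaged over $|z-x_i|\le\sqrt L$.

Changing $a(z)$ to $a(x_i)$ costs $O(1/L)$ per pair. The number of pairs involved is at most a constant times $N$ plus the number closer than $a/2$, and the latter are already counted. So this cost is $O(N\varepsilon)$.

For the second term, choose $\alpha\in[1,2]$ with $\int\mathcal R\,dz\lesssim N\varepsilon$. For $z\in LK'$ we have $\hat f\ge\hat G_1-S\ge c$ on a fixed small disk. Take $\hat\eta$ supported in that disk. Then
$$\int_{LK'}\|\eta*(\chi_z(\nu-n))\|_2^2\,dz\lesssim N\varepsilon.$$
With the windows normalized in the original units,
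$$q(x)=\int\chi_z(x)\,\big[\eta*(\chi_z(\nu-n))\big](x)\,dz,\qquad\lambda=\tilde\alpha/D.$$
For $x\in LK$, the centers outside $LK'$ contribute $O(e^{-cL})$. Cauchy–Schwarz in $z$ completes Eq. (3).

## S4. Upper bound on the energy

We build a random configuration with mean density exactly $n$. Averaging over lattice translations is the floating crystal device [21], and the dislocations supply those anticipated in Refs. [5,6].

Divide $L\Sigma$ into Whitney squares $Q$, whose sides are small multiples of their distances to the boundary. We fill them independently, so interactions between different squares make no contribution to the mean of $F$.

By Eq. (2), $n$ is comparable to a constant $n_Q$ on $Q$. In units of $n_Q^{-1/2}$, the square has side $\ell$, the density is of order one, and $|\nabla^kn|\lesssim\ell^{-k}$ for $k=1,2$. We will show that its mean energy in these units satisfies
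$$\mathbb EF_Q\le c_W\int_Qn^{3/2}+C\ell\log(2+\ell).\tag{S11}$$
For bounded $\ell$, a Poisson process suffices, since it has $\mathbb EF_Q=0$. Now let $\ell$ be large.

### A lattice with dislocations

Put $h=\sqrt\ell$ and write $x=(x_1,x_2)$. For the construction of the map $\Phi$ below, smooth $n$ on the scale $h$. This changes it by $O(h^{-2})$ and gives $|\nabla^kn|\lesssim h^{-1-k}$ for all $k\ge1$. Set $u_j(x_2)=\sqrt{n(jh,x_2)}$ and
$$\Phi_j(x)=\Big(\frac1{u_j(x_2)}\int_{jh}^{x_1}n(t,x_2)\,dt,\ \int_0^{x_2}u_j\Big).$$
Within distance $2h$ of the line $x_1=jh$,
$$\det\nabla\Phi_j=n,\qquad\nabla\Phi_j=\sqrt n\,\mathrm{Id}+O(1/h),\qquad|\nabla^k\Phi_j|\lesssim h^{-k}\quad(k\ge2).$$

We join $\Phi_{j-1}$ to $\Phi_j$ modulo $\Lambda_1$ in the strip $jh\le x_1\le(j+1)h$. Shift $x_1$ so that the strip is $[0,h]$. The mismatch $m=\Phi_j-\Phi_{j-1}$ has a second component depending only on $x_2$. Let
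$$\Pi=t(x_2)+x_1m_2(x_2),\qquad t'=-m_1(0,\cdot),\qquad\nabla^\perp=(-\partial_2,\partial_1).$$
Direct calculation gives $m=\nabla^\perp\Pi+\tilde m$, with $\tilde m_2=0$ and
$$\tilde m_1=-(u_j-u_{j-1})\int_0^{x_1}\Big(\frac n{u_ju_{j-1}}-1\Big)dx_1'.$$
Thus $|\nabla^k\tilde m|\lesssim h^{-1-k}$ for $k\ge0$, and $|\nabla^k\Pi|\lesssim h^{1-k}$ for $k\ge2$.

Orient $\Lambda_1$ so that it contains a horizontal vector, and cut the line $x_1=0$ into intervals of length $h$. On each interval $m(0,\cdot)$ stays within $O(1)$ of one lattice point. Add a fixed large horizontal lattice vector to that point on the first part of the interval, and subtract it on the rest. This defines a piecewise constant function $\mathbf k(x_2)\in\Lambda_1$.

Choose each switching point so that $\int(\mathbf k_1-m_1)\,dx_2=0$ on its interval. It lies in the middle half if the added vector is large enough. Call the switching points and endpoints *cores*. They are at least $h/4$ apart, and there are $O(\ell)$ of them in $Q$.

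Let $\Pi_0=t_0(x_2)+x_1\mathbf k_2(x_2)$, where $t_0'=-\mathbf k_1$ and $t_0=t$ at the endpoints. Let $\Pi_1(x)$ be the average of $\Pi_0(x_1,x_2-sx_1)$ against a smooth even probability density supported in $|s|\le1/10$.

Outside disjoint cones issuing from the cores, $\nabla^\perp\Pi_1=\mathbf k$. In each cone, $\Pi_1$ is an affine function plus a function homogeneous of degree one about the core. Also $|\Pi-\Pi_1|\lesssim h$ and $|\nabla(\Pi-\Pi_1)|\lesssim1$.

Let $\chi(x_1)$ be a smooth cutoff on the scale $h$, equal to one for $x_1\le h/3$ and zero for $x_1\ge2h/3$. Define
$$\Phi=\Phi_j-\chi\tilde m-\nabla^\perp\big(\chi(\Pi-\Pi_1)\big).$$
Near the left side of the strip, off the cores, this equals $\Phi_{j-1}+\mathbf k$. Near the right side it equals $\Phi_j$. So $\Phi$ is a smooth map into $\mathbb R^2/\Lambda_1$ away from the cores.

Let $R(x)\lesssim h$ be the distance to the cores or to the complement of $Q$. The gradient of the last term in $\Phi$ has zero trace. Therefore, for $R\ge1$ and with the original $n$,
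$$|\nabla\Phi-\sqrt n\,\mathrm{Id}|\lesssim R^{-1},\qquad|\det\nabla\Phi-n|\lesssim R^{-2},\qquad|\nabla^k\Phi|\lesssim R^{-k}\ \ (k=2,3).\tag{S12}$$
Also $\int_Q(1+R)^{-2}\lesssim\ell\log\ell$.

### Its energy

Choose a uniform point of $\mathbb R^2/\Lambda_1$. Keep each of its preimages under $\Phi$ independently with probability $p=(1-R_0^2/R^2)_+$, where $R_0$ is a large constant. The preimages with $p>0$ are uniformly separated. The retained points have mean density $w=p\det\nabla\Phi$, and
$$0\le n-w\lesssim(1+R)^{-2}.$$
Add an independent Poisson process of intensity $n-w$. The mean density is now $n$, and the mean energy is that of the retained points in the background $w$.

Take a radial Schwartz function $\eta_1$ whose transform equals one near zero and is supported in a small disk. Split $|x|^{-1}=\varphi+\eta_1*|x|^{-1}*\eta_1$, and let $\varphi_0$ be the value of the second term at zero. The function $\varphi$ and its derivatives decay rapidly at infinity. With $q_1=\eta_1*(\sum p(x_i)\delta_{x_i}-w)$, summed over all preimages,
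$$2\,\mathbb EF_Q=\mathbb EI(q_1,q_1)+\int w(x)\Big[\sum_{x'}p(x')\varphi(x-x')-(\varphi*w)(x)-p(x)\varphi_0\Big]dx.$$
Here $x'$ runs over the other preimages of $\Phi(x)$.

The bracket is always bounded. For large $R(x)$, the nearby points have $x'-x=(\nabla\Phi(x))^{-1}\mathbf b+O(R^{-2}|\mathbf b|^2)$ with $\mathbf b\in\Lambda_1$. Terms with $|\mathbf b|>\sqrt R$ are negligible. By sixfold symmetry, the term linear in the strain involves only its trace, which is $O(R^{-2})$ by Eq. (S12). The bracket therefore equals
$$\sum_{\Lambda_n\setminus\{0\}}\varphi-n\int\varphi-\varphi_0+O(R^{-2})=2c_W\sqrt n+O(R^{-2}).$$
The equality is Ewald's formula. Its reciprocal-space sum vanishes because of the support of $\hat\eta_1$.

To bound $q_1(x)$, let $Y$ be the local inverse of $\Phi$, with its argument shifted so that $Y(0)=x$. Up to negligible tails, $q_1(x)$ is a sum over a translate of $\Lambda_1$ of $p(Y(u))\,\eta_1(Y(u)-x)$, minus the integral of that function.

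Expand $Y(u)-x=\mathsf Au+\mathsf B(u,u)+O(R^{-3}|u|^3)$, with $|\mathsf B|\lesssim R^{-2}$. Since $|\nabla p|\lesssim R^{-3}$, the function equals
$$p(x)\big[\eta_1(\mathsf Au)+\nabla\eta_1(\mathsf Au)\cdot\mathsf B(u,u)\big]+O\big(R^{-3}(1+|u|)^{-3}\big).$$
The bracket is band-limited, so by Poisson summation its lattice sum equals its integral.

Thus $|q_1|\lesssim(1+R)^{-3}$ in $Q$, and $q_1$ decays rapidly outside $Q$. It follows that $\|q_1\|_1\lesssim\ell$. The Coulomb potential of $|q_1|$ receives $O(\log\ell)$ from the boundary and $O(1)$ from the array of cores. Hence $I(q_1,q_1)\lesssim\ell\log\ell$, which proves Eq. (S11).

In the original units, the errors sum to
$$C\sum_Qn_Q\,\mathrm{side}(Q)\log L\lesssim\log L\int\frac n{d_L}\lesssim L\log L.$$

### Fixing the particle number

Let $f$ be bounded, with Lipschitz constant $O(1/L)$. For each choice of lattice translation in $Q$,
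$$\int f\,d\Big(\sum p(x_i)\delta_{x_i}-w\Big)=\int fq_1+O(\ell)=O(\ell).$$
Thinning and the Poisson points add variance $O(\ell^2)$. Summing over squares shows that $\int f\,d(\nu-n)$ has variance $O(N)$.

Let $M$ be the number of particles and $Z=I(\nu-n,n)/L$. Taking $f=1$ and $f=L^{-1}n*|x|^{-1}$ gives $\mathbb E(M-N)^2+\mathbb EZ^2\lesssim N$. Also $I(n,n)\lesssim L^3$.

If $M<N$, add $N-M$ independent points with law $n/N$. If $M>N$, keep a random subset of $N$ points. With $t=N/M$, its mean energy is at most
$$t^2F-t(1-t)LZ+\tfrac12(1-t)^2I(n,n).$$
In both cases, using Eq. (S4) for the second, the conditional mean of $F$ rises by at most
$$C\Big(|M-N|+\frac{(M-N)^2+Z^2}L\Big).$$
This has expectation $O(L)$.

All points lie in $L\Sigma$, where $\zeta(x/L)=0$. So some $N$-particle configuration in $L\Sigma$ has $H\le E_*+CL\log L$. Together with Sec. S3, this proves Proposition 3.

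## S5. Thermal excess energy

Let $\mathcal Z(T)=\frac1{N!}\int e^{-(H-E_0)/T}$. Jensen's inequality gives
$$\langle H-E_0\rangle\le2T\,[\log\mathcal Z(2T)-\log\mathcal Z(T)].$$
By Eq. (S10) and the growth of $\zeta$, we have $\log\mathcal Z(2T)\lesssim N+T^{-1}L\log L$.

For the other term, start from the configuration $(x_i)$ of Sec. S4. Equation (S4) and counting in unit squares give
$$\sum_{i\ne j}r_{ij}^{-1}(1+r_{ij})^{-2}\lesssim N.$$
Displace the particles independently with law $\varsigma$. Here $\varsigma$ is the Poisson kernel $\frac T{2\pi}(|x|^2+T^2)^{-3/2}$, restricted to the unit disk and normalized.

The full kernel turns $1/r$ into $(r^2+T^2)^{-1/2}$, and the normalization factor is $1+O(T)$. So mean pair energies rise by at most $CT/r_{ij}$ for $r_{ij}\le5$. The second moment of $\varsigma$ is $O(T)$, so they rise by $O(T/r_{ij}^3)$ for more distant pairs, and the trap energy rises by $O(NT/L)$. The total increase is $O(NT)$.

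The symmetrized density $\mathcal P$ of the displaced points $y_j$ satisfies
$$N!\,\mathcal P\le\prod_j\sum_i\varsigma(y_j-x_i)\le\prod_j(CT^{-2}M_j),$$
where $M_j$ counts the $x_i$ within distance one of $y_j$. The pair bound gives $\sum_j\log M_j\lesssim N$. The Gibbs variational principle now yields
$$\log\mathcal Z(T)\ge-CN\log(1/T)-CT^{-1}L\log L.$$
Combining the two estimates proves Theorem 2. ∎

## References

1. B. I. Halperin and D. R. Nelson, Phys. Rev. Lett. **41**, 121 (1978).
2. B. Ash, J. Chakrabarti and A. Ghosal, *Static and dynamic properties of two dimensional Coulomb clusters*, arXiv:1701.02338.
3. *Significance of the nature of disorder on the universal features of the spatio-temporal correlations of two-dimensional Coulomb-clusters*, arXiv:2208.00393.
4. G. K. Lavrov and E. G. Nikonov, arXiv:2609.24722.
5. A. A. Koulakov and B. I. Shklovskii, arXiv:cond-mat/9707204.
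6. A. Mughal and M. A. Moore, arXiv:cond-mat/0702652.
7. M. Petrache and S. Serfaty, J. Inst. Math. Jussieu **16**, 501 (2017).
8. OpenAI, *Universal optimality of the triangular lattice*, preprint dated 23 September 2026, github.com/openai/math.
9. M. Faulhuber and P. Petersen, *Uniqueness of the hexagonal lattice's universal optimality*, arXiv:2611.06278.
10. *Vortex crystallization in rapidly rotating Bose–Einstein condensates: I*, arXiv:2612.25476.
11. C. B. Muratov and T. M. Simon, *Wigner crystallization in the plane*, arXiv:2612.00414.
12. L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum* (Springer, 1953).
13. G. Friesecke, R. D. James and S. Müller, Comm. Pure Appl. Math. **55**, 1461 (2002).
14. S. Müller, L. Scardia and C. I. Zeppieri, Indiana Univ. Math. J. **63**, 1365 (2014).
15. G. Lauteri and S. Luckhaus, arXiv:1608.06155.
16. L. Caffarelli, S. Salsa and L. Silvestre, Invent. Math. **171**, 425 (2008).
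17. L. Caffarelli, J. Fourier Anal. Appl. **4**, 383 (1998).
18. H. Cohn and A. Kumar, J. Amer. Math. Soc. **20**, 99 (2007).
19. M. Petrache and S. Serfaty, Proc. Amer. Math. Soc. **148**, 3047 (2020).
20. J. G. Conlon, E. H. Lieb and H.-T. Yau, Commun. Math. Phys. **116**, 417 (1988).
21. M. Lewin, E. H. Lieb and R. Seiringer, Phys. Rev. B **100**, 035127 (2019).
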